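\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\nil}{\mathsf n}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Hyperbolic CR singularities in families]{Holomorphic classification of hyperbolic Cauchy--Riemann singularities in families and KAM theory with complex frequencies}
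\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the local equivalence problem for real analytic surfaces in $\C^2$ at a hyperbolic Cauchy--Riemann (CR) singularity. Since the work of Moser and Webster it has been known that formally equivalent surfaces of this kind need not be biholomorphic.

We show that formal data do suffice once the Bishop invariant varies. For a one-parameter family of surfaces that are not formally quadrics, the principal parts of the Moser--Webster normalization at the exceptional values of the Bishop invariant form a complete system of holomorphic invariants. For all but countably many values of the parameter, the same invariants decide whether the individual members of two such families are biholomorphic. No arithmetic condition is involved.

In higher dimension, near a hyperbolic or parabolic point where the Bishop invariant has non-zero derivative, a real analytic $n$-manifold in $\C^n$ can be holomorphically flattened if and only if it can be formally flattened at the exceptional points. At hyperbolic points the same holds for the Moser--Webster normal form.

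The proofs rest on a KAM-like theorem with complex frequencies for pairs of holomorphic involutions, and on a Cauchy integral over a torus built from their invariant curves.
\end{abstract}

\maketitle

\section{Introduction}

This article deals with the local equivalence problem for real analytic submanifolds of real dimension $n$ in $\C^n$. At a totally real point such a manifold has no local invariant. Invariants appear at the \emph{CR singularities}, where the tangent space contains a complex line. Bishop \cite{Bi} showed that near a generic CR singularity a surface in $\C^2$ can be written as
$$w=|z|^2+\gamma(z^2+\bar z^2)+O(|z|^3),\qquad \gamma\ge0 .$$
The singularity is \emph{elliptic}, \emph{parabolic} or \emph{hyperbolic} according as the Bishop invariant $\gamma$ is less than, equal to or greater than $\frac12$.

In the elliptic case, formally equivalent surfaces are biholomorphic. This is due to Moser and Webster \cite{MW} for $\gamma>0$, and to Moser \cite{Mo85} and Huang and Yin \cite{HY} for $\gamma=0$. In every dimension, an elliptic singularity can be \emph{flattened}, that is, mapped holomorphically into $\C\times\R^{n-1}$ \cite{MW,Hu}.

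Both statements fail in the hyperbolic case. Write $2\cos\theta=1/\gamma$, and call $\gamma$ \emph{exceptional} if $\theta\in\pi\Q$. For non-exceptional $\gamma$ there are only countably many formal classes of surfaces, and each contains a flat algebraic normal form. But the normalizing transformation may diverge \cite{MW}, even for a flat surface \cite{Go96}. For surfaces that are formally quadrics, convergence is governed by the arithmetic of $\theta$ \cite{Go94,Go04,Ch}. The other non-exceptional surfaces are called \emph{non-degenerate}. Stolovitch and Zhao \cite{SZ} developed a KAM theory for them and found a Cantor-like family of holomorphic curves that meet the surface along hyperbolas. Moduli are known for flat exceptional surfaces \cite{KS} and for manifolds with a hypersurface of parabolic points \cite{AG}; see \cite{GS} for a recent survey. These results do not say when two non-degenerate hyperbolic surfaces are equivalent, or when the normalization of a given one converges.

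Our purpose is to answer these questions for surfaces that move in a family along which $\gamma$ has non-zero derivative. The coefficients of the normalizing transformation are then meromorphic functions of the parameter, with poles at the exceptional values. We prove that their principal parts classify the family holomorphically. We also prove that, outside a countable set of parameters, a biholomorphic equivalence between two single members forces the two families to be locally equivalent. So, with countably many exceptions, the holomorphic class of a member is decided by the Taylor series of the family at the nearby exceptional values. In dimension $n\ge3$ the Bishop invariant of a single generic manifold already varies along the singular set. There we show that the obstructions to flattening and to normalization are purely formal.

The main tool is a version of the KAM-like theorem of \cite{SZ} in which the frequency is a complex number. Complex frequencies go back to Arnold \cite{Ar}. They were developed by Risler \cite{Ri} for circle maps and by Carminati, Marmi and Sauzin \cite{CMS} for standard twist maps. Krikorian \cite{Kr} combined KAM schemes on complex domains with the Cauchy formula to prove the divergence of Birkhoff normal forms. We also use Moser's modifying terms \cite{Mo67}, Zung's description of a normalization by a torus action \cite{Zu}, and the factorization of formal diffeomorphisms of Connes and Kreimer \cite{CK}.

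The idea of studying convergence through a complex parameter is due to Ilyashenko \cite{Il} and P\'erez-Marco \cite{PM}; it was applied to CR singularities by Chen \cite{Ch}. That method treats polynomial families with a fixed linear part and gives a polar exceptional set. Here the families are arbitrary, the linear part may vary, and the exceptional set is countable. Fierobe and Sorrentino \cite{FS} proved that the existence of one curve of periodic points of a twist map is an analytic condition. Theorem \ref{thmA} is a statement of this kind for the full conjugacy problem.

\section{Main results}

We first recall the construction of Moser and Webster (\cite{MW}; see also \cite[Section 2]{GS}). Let $M\subset\C^n$ be a real analytic $n$-manifold. Let $p\in M$ be a point where the complex tangent space is a line and $0<\gamma<\infty$. The complexification $\cM$ of $M$ carries an antiholomorphic involution $\rho$ with fixed set $M$. The inclusion of $M$ extends to a two-sheeted branched covering $\pi:\cM\to\C^n$. Let $\tau_1$ be its deck transformation and let $\tau_2=\rho\tau_1\rho$.

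By a \emph{pair} we mean two holomorphic or formal involutions $\tau=(\tau_1,\tau_2)$ at a common fixed point. A \emph{conjugacy} from $\tau$ to $\tau'$ is an invertible germ $\Phi$ with $\Phi\tau_j=\tau_j'\Phi$ for $j=1,2$. It is \emph{real} if it commutes with $\rho$. We use the following facts, in both the holomorphic and the formal category.
\begin{itemize}
\item The $\tau_1$-invariant functions are the functions $F\circ\pi$.
\item The relation $F\circ\pi=\pi'\circ\Phi$ is a bijection between equivalences $F$ from $M$ to $M'$ and real conjugacies $\Phi$ from $\tau$ to $\tau'$.
\item Each $\tau_j$ fixes a smooth hypersurface that contains the CR singular points. At such a point, $d(\tau_1\tau_2)$ has the eigenvalues $e^{2i\theta},e^{-2i\theta},1,\dots,1$, where $2\cos\theta=1/\gamma$.
\end{itemize}
For $\gamma\ge\frac12$ we take $\theta\in[0,\frac\pi2)$. Parabolic points count as exceptional.

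For $x=(\xi,\eta,y)\in\C^2\times\C^{n-2}$ put $\omega=\xi\eta$ and $I=(\omega,y)$. The \emph{normal forms} are the pairs $T^\Theta$ given by
\begin{equation}\label{nf}
T_1^\Theta x=(e^{i\Theta}\eta,\,e^{-i\Theta}\xi,\,y),\qquad T_2^\Theta x=(e^{-i\Theta}\eta,\,e^{i\Theta}\xi,\,y),
\end{equation}
where $\Theta$ is a function of $I$, and $\rho(x)=\bar x$. At a non-exceptional hyperbolic point there is a real formal conjugacy from some $T^\Theta$, with $\Theta(0)=\theta$, to $\tau$. A surface is non-degenerate exactly when $\Theta$ is not constant.

A \emph{family} of surfaces is given by
\begin{equation}\label{family}
M_t:\quad w=|z|^2+\gamma(t)(z^2+\bar z^2)+f(z,\bar z,t),\qquad f=O(|z|^3),
\end{equation}
where $t$ ranges over an open set $J\subset\R^d$, and $\gamma>0$ and $f$ are real analytic. The facts above hold with parameters, since they apply to the manifold $\bigcup_t M_t\times\{t\}$.

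For an equivalence $F$ between two surfaces of the form \eqref{family}, the number $\partial F_1/\partial z(0)$ is real and non-zero. \emph{We always require it to be positive.} The other equivalences are recovered by replacing one surface by its image under $z\mapsto-z$. Two families are \emph{formally equivalent at $t_0$} if there is an equivalence $F(z,w,t)$ from $M_t$ to $M_t'$ that is a formal power series in $(z,w,t-t_0)$, with $F(0,0,t)=0$. They are \emph{holomorphically equivalent at $t_0$} if there is a convergent one.

\subsection{Equivalence is an analytic condition}

In the first theorem the Bishop invariant may or may not vary.

\begin{thm}\label{thmA}
Let $(M_t)$ and $(M_t')$ be families of hyperbolic surfaces over $J\subset\R^d$. Let $\mathcal E$ be the set of $t$ for which $M_t$ is non-exceptional, non-degenerate and holomorphically equivalent to $M_t'$. Then $\mathcal E$ is covered by countably many sets $A_i$ with the following properties. Each $A_i$ is a closed real analytic subset of an open ball $U_i\subset J$. There is a map $F_i(z,w,t)$, holomorphic near $\{0\}\times U_i$, which is an equivalence from $M_t$ to $M_t'$ for every $t\in A_i$.
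\end{thm}

A proper analytic subset of an interval is countable. This gives the following corollary.

\begin{cor}\label{corA}
If $d=1$, the two families are holomorphically equivalent at all but countably many points of $\mathcal E$.
\end{cor}

\begin{remark}
Non-degeneracy cannot be dropped. Let $\psi(x)=(1+\frac{1+ib}2\xi)x$ with $b\in\R$, and let $\tau_1=\psi^{-1}T_1^\theta\psi$. For non-exceptional $\theta$ the corresponding surface is formally a quadric \cite{Go04}, so it is holomorphically a quadric for almost every $\theta$ \cite{Go94}. For each non-Brjuno irrational $\theta/\pi$, it is holomorphically a quadric only if $b$ lies in a polar set \cite{Ch}. So for a suitable $b$, the set of $\theta$ for which it is holomorphically a quadric has full measure and empty interior.
\end{remark}

\subsection{A formal principle and a complete system of invariants}

Now let $J$ be an interval on which the derivative $\dot\gamma$ does not vanish. We call the family non-degenerate if one of its non-exceptional hyperbolic members is non-degenerate.

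\begin{thm}\label{thmB}
Let $(M_t)$ and $(M_t')$ be non-degenerate families with the same function $\gamma(t)$, where $\dot\gamma\neq0$. Let $\gamma(t_*)\ge\frac12$. Suppose that the families are formally equivalent at $t_*$ and at every exceptional $t_0$ in a neighborhood of $t_*$. Then the formal equivalence at $t_*$ is unique and converges.
\end{thm}

The theorem includes parabolic points. An example is the generic collision of an elliptic and a hyperbolic point, parametrized by the position of the singular point.

To make the invariants explicit, suppose that $\gamma>\frac12$ on $J$, and use $\theta$ as the parameter. By Lemma \ref{formal} below, a non-degenerate family has a formal normal form with
$$\Theta=\theta+c(\theta)\,\omega^s,$$
where $s\ge1$ and $c\not\equiv0$ is real and meromorphic near $J$. We call a parameter \emph{regular} if it is neither a zero nor a pole of $c$. This excludes only a discrete set. Near a regular parameter let $\varsigma=\pm1$ be the sign of $c$. There is then a unique formal conjugacy $N$ from $T^{\theta+\varsigma\omega^s}$ to the pair of the family whose linear part is a positive multiple of the identity. Its coefficients are meromorphic in $\theta$, with poles only at exceptional values.

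At a regular exceptional value $\theta_0$ there is a unique factorization
\begin{equation}\label{birk}
N=H\circ P_{\theta_0}
\end{equation}
such that the coefficients of $H$ are holomorphic at $\theta_0$, and those of $P_{\theta_0}-\id=O(|x|^2)$ are polynomials in $(\theta-\theta_0)^{-1}$ without constant term (Lemma \ref{factor}). We call $P_{\theta_0}$ the \emph{principal part} of the family at $\theta_0$. Each of its coefficients is computed from finitely many Taylor coefficients of \eqref{family} at that parameter.

\begin{thm}[Classification]\label{thmC}
Let $(M_t)$ and $(M_t')$ be non-degenerate families of hyperbolic surfaces with the same function $\gamma(t)$, where $\dot\gamma\ne0$. For $t_*$ regular for both families, consider the following statements.
\begin{enumerate}
\item[(i)] $(s,\varsigma)=(s',\varsigma')$ at $t_*$, and $P_{\theta_0}=P'_{\theta_0}$ for every exceptional $\theta_0$ in some neighborhood of $\theta(t_*)$.
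\item[(ii)] The families are holomorphically equivalent at $t_*$.
\item[(iii)] The two surfaces $M_{t_*}$ and $M_{t_*}'$ are holomorphically equivalent.
\end{enumerate}
Then {\rm(i)} and {\rm(ii)} are equivalent. For all but countably many $t_*$, the three statements are equivalent.
\end{thm}

Take for $(M_t')$ the family of normal forms. We find that, for all but countably many $t_*$, the surface $M_{t_*}$ is biholomorphic to its Moser--Webster normal form if and only if the coefficients of $N$ have no poles in some fixed neighborhood of $\theta(t_*)$.

\begin{remark}
The invariants are not trivial. Let $\Theta=\theta+\omega^s$ and $k>2s$. Put $\tau_1=\psi T_1^\Theta\psi^{-1}$, where $\psi(x)=(\xi+ib(\theta)\xi^{k+1},\eta)$ and $b$ is real analytic. Then
$$N(x)=x+\frac{b(\theta)}{\sin k\theta}\,\bigl(\xi^{k+1}\cos k\theta,\ \eta^{k+1}\bigr)+O(|x|^{k+2}).$$
So the residues at the zeros of $\sin k\theta$ can be chosen independently of each other. We do not determine which infinite collections of principal parts occur. Some exceptions in (iii) are unavoidable, since $b$ may vanish at a parameter where $N$ has a pole of higher degree, and more generally two different families may share a member.
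\end{remark}

\subsection{Flattening and normal form in higher dimension}

We say that an $n$-manifold $M\subset\C^n$ is holomorphically (formally) \emph{flat} at $p$ if there are $n-1$ holomorphic (formal) functions at $p$ that have independent differentials and are real on $M$. At a hyperbolic point, we say that $M$ is holomorphically (formally) \emph{normalizable} if there is a real holomorphic (formal) conjugacy from some $T^\Theta$, with $\Theta(0)=\theta$, to its pair. Both formal properties hold at every non-exceptional hyperbolic point \cite{MW}.

\begin{thm}\label{thmD}
Let $M\subset\C^n$ be a real analytic $n$-manifold. Let $p$ be a CR singular point with a one-dimensional complex tangent space and $\frac12\le\gamma(p)<\infty$. Suppose that the singular set contains a real analytic arc $\Gamma$ through $p$ along which $\gamma$ has non-zero derivative at $p$.
\begin{enumerate}
\item[(a)] $M$ is holomorphically flat at $p$ if and only if it is formally flat at every exceptional point of $\Gamma$ near $p$.
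\item[(b)] If $p$ is hyperbolic, $M$ is holomorphically normalizable at $p$ if and only if it is formally normalizable at every exceptional point of $\Gamma$ near $p$.
\end{enumerate}
\end{thm}

\begin{cor}
Under these hypotheses, suppose that near $p$ the manifold $M$ lies in a $C^\infty$ generic submanifold of dimension $n+1$ foliated by complex curves. Then $M$ is holomorphically flat at $p$.
\end{cor}

\begin{proof}
The foliation has $n-1$ independent smooth real first integrals. They are CR functions on a generic submanifold, so at each point their Taylor series are restrictions of formal holomorphic series. Hence $M$ is formally flat at every point near $p$.
\end{proof}

\noindent\emph{Sketch of the proofs.} The KAM-like theorem gives an invariant curve for each frequency in a complex set that touches the real axis at Diophantine points. For Theorem \ref{thmA} we let the frequency run around a circle that crosses the real axis at two such points. The core circles of the invariant curves sweep out a torus around the origin, which depends holomorphically on $t$. A conjugacy close to the identity must match the parametrized tori of the two surfaces. It is therefore given by a Cauchy integral, and this integral is holomorphic in $t$ whether or not a conjugacy exists.

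For Theorems \ref{thmB} and \ref{thmD} we use formal objects that involve no choices. The KAM-like theorem shows that for non-real $\theta$ they converge on a ball whose radius is a fixed power of $|\IM\theta|$. The formal hypotheses remove their poles. The maximum principle then carries the convergence to real $\theta$.

\medskip
Section \ref{sec:pre} contains the formal preliminaries. The KAM-like theorem is proved in Section \ref{sec:kam}, except for its linear step, which is postponed to Section \ref{sec:coh}. Theorem \ref{thmA} is proved in Section \ref{sec:A}, and the other theorems in Section \ref{sec:B}.

\section{Preliminaries and notations}\label{sec:pre}

We use the maximum norm on $\C^n$, and $\Delta_r$ is the polydisc of radius $r$ about the origin. We put
$$R_\varphi x=(e^{i\varphi}\xi,e^{-i\varphi}\eta,y),\qquad Sx=(\eta,\xi,y),\qquad Z_0=i(\xi\partial_\xi-\eta\partial_\eta).$$
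Thus $T_1^\theta=R_\theta S$, $T_2^\theta=R_{-\theta}S$ and $T_1^\theta T_2^\theta=R_{2\theta}$.

The complexification of \eqref{family} has coordinates $(z,\tilde z)$, where $\tilde z$ stands for $\bar z$. In these coordinates the involutions are holomorphic in $t$, and the linear part of $\tau_1$ is $(z,-z/\gamma-\tilde z)$. When $\sin\theta\neq0$, the substitution
\begin{equation}\label{lin}
z=i(e^{-i\theta/2}\xi+e^{i\theta/2}\eta),\qquad \tilde z=-i(e^{i\theta/2}\xi+e^{-i\theta/2}\eta)
\end{equation}
turns the linear part of the pair into $T^\theta$. For real $\theta$ it turns $\rho$ into complex conjugation. The map $N$ of Section 2 is written in the coordinates $(\xi,\eta)$.

\subsection{Formal normal forms}

Let $\K$ be one of the following fields: $\C$, with $\theta\in\C\setminus\pi\Q$; the meromorphic functions of $\theta$ on a connected open set; or the formal Laurent series $\C((\theta-\theta_0))$. In each case $e^{2i\theta}$ is not a root of unity in $\K$. The next lemma is essentially in \cite{MW}. We include the proof because we need it over these fields.

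\begin{lemma}\label{formal}
Let $\tau$ be a formal pair over $\K$ with linear part $T^\theta$. All normal forms below have $\Theta(0)=\theta$.
\begin{enumerate}
\item[(a)] There is a conjugacy $N=\id+O(|x|^2)$ from some $T^\Theta$ to $\tau$. The coefficients of $N$ and $\Theta-\theta$ are polynomials in those of $\tau$, in $e^{\pm i\theta}$, and in the elements $1/\sin k\theta$, $k\geq1$.
\item[(b)] The conjugacies from $T^\Theta$ to $T^{\Theta'}$ are the invertible maps $(a(I)\xi,a(I)\eta,g(I))$ with $\Theta'(a^2\omega,g)=\Theta$.
\item[(c)] The vector field $Z=N_*Z_0$ is the same for every conjugacy $N$ from a normal form to $\tau$. It satisfies $(\tau_j)_*Z=-Z$. It annihilates every function that is invariant under $\tau_1$ and $\tau_2$.
\item[(d)] Let $n=2$ and suppose that $\Theta=\theta+c\,\omega^s+\cdots$ in {\rm(a)}, with $c\ne0$. There is a unique conjugacy $N^0=\id+O(|x|^2)$ from $T^{\theta+c\omega^s}$ to $\tau$. Its coefficients are polynomials in $1/c$ and the quantities in {\rm(a)}. A conjugacy from $\tau$ to a second such pair $\tau'$ can exist only if $s=s'$. The conjugacies are then the maps
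\begin{equation}\label{conj}
N'^0\circ(a\,\id)\circ(N^0)^{-1},\qquad a\in\K,\quad a^{2s}=c/c'.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By the Poincar\'e--Dulac procedure, whose divisors are the $\sin k\theta$ up to constants and powers of $e^{i\theta}$, we may assume that $\sigma=\tau_1\tau_2$ commutes with $R_{2\theta}$. Then $R_{2\theta}$ is the semisimple part of $\sigma$ on each jet space. Since $\tau_j\sigma\tau_j=\sigma^{-1}$, the uniqueness of the Jordan decomposition gives $\tau_jR_{2\theta}=R_{-2\theta}\tau_j$. Hence
\begin{equation}\label{prenf}
\tau_j(x)=(A_j(I)\eta,\ B_j(I)\xi,\ C_j(I)).
\end{equation}
The induced map on $I$ is an involution with unipotent linear part, so it is the identity. Thus $A_jB_j=1$ and $C_j=y$. The substitution $(\nu\xi,\nu^{-1}\eta,y)$, with $\nu=(A_1A_2)^{1/4}$ and $\nu(0)=1$, achieves $A_1A_2=1$. This is \eqref{nf}.

(b) A conjugacy commutes with the semisimple part $R_{2\theta}$, so it has the form $(a(I)\xi,b(I)\eta,g(I))$. The conjugacy equations become $ae^{\pm i\Theta}=b\,e^{\pm i\Theta'(ab\omega,g)}$. They give $a^2=b^2$ and $a(0)=b(0)\neq0$. Hence $a=b$, and the stated relation follows.

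(c) The maps in (b) preserve $Z_0$, and each $T_j^\Theta$ reverses it. A function invariant under $T_1^\Theta T_2^\Theta$ is invariant under $R_{2\theta}$, so it is a function of $I$.

(d) Write $\Theta=\theta+c\,\omega^s(1+e(\omega))$. By (b), the map $x\mapsto(1+e)^{1/2s}x$ is a conjugacy from $T^\Theta$ to $T^{\theta+c\omega^s}$. Between two normal forms of the latter kind, the relation in (b) reads $c'(a^2\omega)^{s'}=c\,\omega^s$. This gives the remaining assertions.
\end{proof}

Suppose that $\theta$ is real and $\tau_2=\rho\tau_1\rho$. Then $\rho N^0\rho$ is a conjugacy from $T^{\theta+\bar c\omega^s}$ to $\tau$, so $c$ and $N^0$ are real by (d). The map $N$ of Section 2 is $N^0\circ(|c|^{-1/2s}\id)$.

\begin{lemma}\label{factor}
The factorization \eqref{birk} exists and is unique.
\end{lemma}

\begin{proof}
The linear part of $H$ must be that of $N$. It is $a\,\id$, with $a$ holomorphic and non-zero at $\theta_0$. In degree $k\ge2$, equation \eqref{birk} reads $N_k=H_k+aP_k+Q_k$, where $Q_k$ depends only on the terms of $H$ and $P$ of lower degree. So $P_k$ and $H_k/a$ must be the principal part and the regular part of $(N_k-Q_k)/a$.
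\end{proof}

\subsection{A maximum principle}

\begin{lemma}\label{max}
Let $D$ be a closed disc with real center $\theta_*$. Let $F=\sum_\nu F_\nu(\theta)x^\nu$ be a formal series whose coefficients are holomorphic near $D$. Suppose there are $\kappa,C>0$ and an integer $m\geq1$ such that, for every non-real $\theta\in\partial D$, the series converges for $|x|<\kappa|\IM\theta|^m$ and its sum is bounded by $C$. Then $F$ converges near $(\theta_*,0)$.
\end{lemma}

\begin{proof}
Let $\varrho$ be the radius of $D$, and put $q(\theta)=((\theta-\theta_*)^2-\varrho^2)/2\varrho$. On $\partial D$ we have $|q|=|\IM\theta|$. By Cauchy's inequalities and continuity, $|q^{m|\nu|}F_\nu|\le C\kappa^{-|\nu|}$ on $\partial D$, and hence on $D$. Finally, $|q|$ is bounded below near $\theta_*$.
\end{proof}

\section{An abstract KAM-like theorem with complex frequencies}\label{sec:kam}

We call a set $\cD\subset\C$ \emph{$\delta$-admissible} if
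$$|\IM\alpha|\le\tfrac1{10}\quad\text{and}\quad\dist(k\alpha,\pi\Z)\ge\delta/k^2\qquad\text{for all }\alpha\in\cD,\ k\ge1 .$$
The exponents below are chosen for convenience. In Sections 4.1, 4.2 and \ref{sec:coh}, constants depend only on $n$.

\begin{thm}\label{kam}
For each $n\ge2$ there is $\delta_*>0$ with the following property. Let $0<\delta\le\delta_*$ and let $\cD$ be $\delta$-admissible. Let $\Theta$ be a function of $I$, holomorphic on $\Delta_{10}$, with $|\IM\Theta|\le\frac1{10}$. Let $\tau$ be a holomorphic pair with $|\tau_j-T_j^\Theta|\le\delta^{101}$ on $\Delta_{10}$. Then there are continuous maps
$$K:\Delta_4\times\cD\to\C^n,\qquad\beta:\Delta_4\times\cD\to\C,$$
holomorphic in $x$, such that:
\begin{enumerate}
\item $|K-x|\le\delta^{85}$ and $|\beta|\le\delta^{85}$, and $\beta$ depends on $x$ only through $I$;
\item on $\Delta_4\times\operatorname{int}\cD$, both maps are holomorphic, and their first derivatives are bounded by a constant depending only on $n$;
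\item if $x\in\Delta_3$ and $\alpha=\Theta(x)+\beta(x,\alpha)$, then
$$\tau_j(K(x,\alpha))=K(T_j^\alpha x,\alpha),\qquad j=1,2 .$$
\end{enumerate}
If $\tau$ depends holomorphically on parameters, so do $K$ and $\beta$.
\end{thm}

\subsection{Iteration argument}

We treat the frequency as an extra coordinate. On $\C^n\times\C$ consider the involutions $\cT_j(x,\alpha)=(T_j^\alpha x,\alpha)$ and the open sets
$$W(r,h)=\Delta_r\times\{\alpha:\dist(\alpha,\cD)<h\}.$$
For non-real $\alpha$ these sets are not invariant. We therefore iterate on the transition map between the normalizations of the two involutions, which avoids composing with $\cT_j$ in the estimates. A vector field $v$ on $W$ is called $\cT_j$-invariant if $\cT_j^*v=v$ on $W\cap\cT_jW$.

\begin{lemma}[Main step]\label{split}
Let $4\le r\le5$, let $\delta$ be small, and let $\cD$ be $\delta$-admissible. Let $f$ be a holomorphic vector field on $W=W(r,\delta^8)$ with $|f|\le\delta^{100}$. Then there are holomorphic vector fields $v_1,v_2$ on $W$, given by bounded linear operators applied to $f$, such that $v_j$ is $\cT_j$-invariant and
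$$|v_j|\le\delta^{87}\ \text{ on }W,\qquad|f+v_1-v_2|\le\delta^{200}\ \text{ on }W(r-\delta,\delta^8).$$
\end{lemma}

The proof is given in Section \ref{sec:coh}.

\begin{prop}\label{iter}
Let $\delta$ be small and let $\cD$ be $\delta$-admissible. Let $\phi$ be holomorphic on $W(5,\delta^8)$, with $|\phi-\id|\le\delta^{100}$. Then there are continuous maps $G_1,G_2:\Delta_4\times\cD\to\C^{n+1}$ such that
$$|G_j-\id|\le\delta^{86},\qquad\phi\circ G_1=G_2,\qquad G_j\cT_j=\cT_jG_j\ \text{ on }\Delta_3\times\cD .$$
They are holomorphic in $x$ and in any parameters on which $\phi$ depends holomorphically. On $\Delta_4\times\operatorname{int}\cD$ they are holomorphic, with $\|dG_j\|\le2$.
\end{prop}

\begin{proof}
Put
$$\delta_0=\delta,\quad\delta_{\nu+1}=\delta_\nu^{3/2},\qquad r_0=5,\quad r_{\nu+1}=r_\nu-2\delta_\nu,\qquad W_\nu=W(r_\nu,\delta_\nu^8).$$
Then $r_\nu\ge\frac92$, and $\cD$ is $\delta_\nu$-admissible for every $\nu$. Let $\phi_0=\phi$.

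Suppose that $\phi_\nu=\id+f$ with $|f|\le\delta_\nu^{100}$ on $W_\nu$. Let $g_{j,\nu}$ be the time-one map of the field $v_j$ of Lemma \ref{split}, and set
$$\phi_{\nu+1}=g_{2,\nu}^{-1}\circ\phi_\nu\circ g_{1,\nu}.$$
On $W'=W(r_\nu-\delta_\nu,\delta_\nu^8/2)$ the first derivatives of $f$, $v_1$ and $v_2$ are $O(\delta_\nu^{79})$. During the composition, a point of $W_{\nu+1}$ moves by at most $3\delta_\nu^{87}$, and the ball of that radius about it lies in $W'$. So on $W_{\nu+1}$,
$$|\phi_{\nu+1}-\id|\le|f+v_1-v_2|+O(\delta_\nu^{166})\le\delta_\nu^{150}=\delta_{\nu+1}^{100}.$$
On the same set, $|g_{j,\nu}-\id|\le\delta_\nu^{87}$ and $\|dg_{j,\nu}\|\le1+\delta_\nu^{78}$.

The map $G_{j,\nu}=g_{j,0}\circ\dots\circ g_{j,\nu-1}$ sends $W_\nu$ into $W_0$, and $\|dG_{j,\nu}\|\le2$. Hence $|G_{j,\nu+1}-G_{j,\nu}|\le2\delta_\nu^{87}$ on $W_{\nu+1}$. So $G_{j,\nu}$ converges uniformly on $\Delta_4\times\cD$ to a map $G_j$ with the stated bounds and regularity. The identity $\phi\circ G_{1,\nu}=G_{2,\nu}\circ\phi_\nu$ gives $\phi\circ G_1=G_2$ in the limit.

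If the initial point lies in $\Delta_3\times\cD$, all the flow lines used to define $G_{j,\nu}$ stay in $\{|x|<\frac72\}$. Their images under $\cT_j$ stay in $\{|x|<4\}$, because $\frac72e^{0.11}<4$. By invariance, these images are again flow lines. Hence $G_{j,\nu}\cT_j=\cT_jG_{j,\nu}$ on $\Delta_3\times\cD$, and we pass to the limit.
\end{proof}

\subsection{Proof of Theorem \ref{kam}}

Since $\IM\Theta$ is bounded, the derivatives of $\Theta$ are bounded on $\Delta_{19/2}$. Let $U_1(x)=R_{\Theta(x)/2}\,x$ and $U_2=U_1^{-1}$, so that $T_j^\Theta=U_jSU_j^{-1}$. The map
$$h_j=\tfrac12\bigl(\id+S\,U_j^{-1}\tau_jU_j\bigr)$$
equals $\id+O(\delta^{101})$ on $\Delta_8$, and $h_j\circ(U_j^{-1}\tau_jU_j)=Sh_j$. Therefore $H_j=U_jh_j^{-1}U_j^{-1}$ equals $\id+O(\delta^{101})$ on $\Delta_7$, and
$$\tau_jH_j=H_jT_j^\Theta\quad\text{on }\Delta_4 .$$

Let $\chi=H_2^{-1}H_1$, and apply Proposition \ref{iter} to
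$$\phi(x,\alpha)=\bigl(\chi(x),\ \alpha+\Theta(\chi(x))-\Theta(x)\bigr).$$
Write $G_j=(X_j,A_j)$. The equation $\phi\circ G_1=G_2$ allows us to define
$$K=H_1(X_1)=H_2(X_2),\qquad B=A_1-\Theta(X_1)=A_2-\Theta(X_2).$$
The commutation relations read $X_j\circ\cT_j=T_j^{A_j}X_j$ and $A_j\circ\cT_j=A_j$. So $B$ is invariant under $\cT_1$ and $\cT_2$. For fixed $\alpha$ it is then invariant under $R_{2\alpha}$ near $x=0$. Since $e^{2i\alpha}$ is not a root of unity, $B$ is a function of $(I,\alpha)$.

Put $\beta=\alpha-\Theta(x)-B$. Properties (1) and (2), and the dependence on parameters, follow from Proposition \ref{iter}. The condition in (3) says that $B=0$, that is, $A_j=\Theta(X_j)$. In that case
$$K(T_j^\alpha x,\alpha)=H_j(T_j^\Theta X_j)=\tau_j(K(x,\alpha)).$$
This proves the theorem.\qed

\subsection{Non-real frequencies}

For non-real $\theta$, Moser and Webster \cite{MW} proved that the normalization converges. We need a lower bound for the radius of convergence.

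\begin{cor}\label{radius}
Let $\tau$ be a pair that is holomorphic and bounded by $C_0$ on $\Delta_{1/C_0}$. Suppose that its linear part is $T^\theta$, with $0<|\IM\theta|\le\frac1{20}$. There is $\kappa=\kappa(n,C_0)>0$ such that the following holds with $r=\kappa|\IM\theta|^{102}$.
\begin{enumerate}
\item[(a)] The field $Z$ converges on $\Delta_r$ and is bounded there by $4r$.
\item[(b)] In the situation of Lemma \ref{formal}{\rm(d)}, suppose that $|c|\ge1/C_0$. Then $N^0$ and its inverse converge and are bounded by $2|x|$ for $|x|<\kappa'r^{s+1}$, where $\kappa'=\kappa'(s,C_0)>0$.
\end{enumerate}
\end{cor}

\begin{proof}
Put $\delta=r^{1/102}$. For small $\kappa$, the disc $\cD=\{|\alpha-\theta|\le\delta\}$ is $\delta$-admissible, and $r^{-1}\tau_j(rx)$ is within $\delta^{101}$ of $T_j^\theta$ on $\Delta_{10}$. Apply Theorem \ref{kam} to the rescaled pair, with $\Theta\equiv\theta$. By Rouch\'e's theorem, the equation $\alpha=\theta+\beta(x,\alpha)$ has a unique solution $\alpha=\tilde\Theta(I)$ in $\cD$, and $\tilde\Theta$ is holomorphic.

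The map $x\mapsto K(x,\tilde\Theta(I))$ is close to the identity and carries $T^{\tilde\Theta}$ to the rescaled pair. The preimage of $0$ is fixed by both $T_j^{\tilde\Theta}$, so it has the form $(0,0,y_0)$. After a translation in $y$ we may assume that $y_0=0$. Comparing eigenvalues gives $\tilde\Theta(0)\equiv\pm\theta\bmod\pi$. Since $\tilde\Theta(0)\in\cD$, we get $\tilde\Theta(0)=\theta$.

Now undo the scaling. We obtain a conjugacy $\tilde N$ from a normal form, still written $T^{\tilde\Theta}$, to $\tau$. On $\Delta_{3r}$ it satisfies $|\tilde N-\id|\le\delta^{84}r$ and $|\tilde\Theta-\theta|\le1$. By Lemma \ref{formal}(c), $Z=\tilde N_*Z_0$. This proves (a).

For (b), Lemma \ref{formal}(b) gives $(N^0)^{-1}\tilde N(x)=b(\omega)x$, where
$$b^{2s}=\frac{\tilde\Theta-\theta}{c\,\omega^s}$$
and $|b(0)-1|\le\delta^{84}$. The right side is holomorphic and bounded by $C_0r^{-2s}$ for $|\omega|<r^2$. By the Schwarz lemma, $b$ converges and stays close to $1$ when $|\omega|$ is at most a small multiple of $r^{2s+2}$. So $\tilde N$ and $b(\omega)x$ are both $C^1$-close to the identity when $|x|$ is at most a small multiple of $r^{s+1}$. Both maps fix $0$, and (b) follows.
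\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sec:A}

\subsection{An integral formula for conjugacies}

The following statement does not use the real structure.

\begin{prop}\label{formula}
Let $\tau^t$ and $\tau'^t$ be pairs at $0\in\C^2$ that depend holomorphically on $t\in(\C^d,0)$. Suppose that $\tau^0=\tau'^0$, that this pair has linear part $T^\theta$ with $\theta\in\R\setminus\pi\Q$, and that its formal normal form is not linear. Let $V$ be a neighborhood of $0\in\C^2$. Then there is a map $\Psi(t,x)$, holomorphic near $(0,0)$, with the following property. If $t$ is small enough, and $\Phi$ is a conjugacy from $\tau^t$ to $\tau'^t$ that is holomorphic and uniformly close enough to the identity on $V$, then $\Phi=\Psi(t,\cdot)$ near $0$. The required closeness does not depend on $t$.
\end{prop}

\begin{proof}
\emph{Step 1: choice of the frequencies.} Truncate $N^0$ and compose it with a scalar. This gives coordinates in which
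$$\tau_j^0=T_j^{\theta+\omega^s}+O(|x|^{404s+2}).$$
Rescale $x$ by a small factor $r$, and put
$$\varepsilon=r^{2s},\qquad\delta=\varepsilon^2,\qquad\Theta=\theta+\varepsilon\omega^s .$$
For small $r$, the new polydisc $\Delta_{10}$ is relatively compact in $V$. On it, $|\IM\Theta|\le\frac1{10}$ and $|\tau_j^0-T_j^\Theta|\le\frac12\delta^{101}$.

In $[\theta-1,\theta+1]$, the numbers $\alpha$ with $\dist(k\alpha,\pi\Z)<12\varepsilon_0^2/k^2$ for some $k\ge1$ form a set of measure $O(\varepsilon_0^2)$. So for every small $\varepsilon_0$ there is $\varepsilon\in[\varepsilon_0,2\varepsilon_0]$ such that $\{\theta-\varepsilon,\theta+\varepsilon\}$ is $3\delta$-admissible. We fix such an $\varepsilon$, small enough for what follows, and put
$$\cD=\bigl\{\theta+\varepsilon v:\ \tfrac12\le|v|\le2,\ \ \bigl||\RE v|-1\bigr|\le2|\IM v|\bigr\}.$$
For $\alpha\in\cD$, one of the two points $\alpha_0=\theta\pm\varepsilon$ satisfies $|\RE\alpha-\alpha_0|\le2|\IM\alpha|$. Then $|\alpha_0-b|\le3|\alpha-b|$ for every real $b$. Hence $\cD$ is $\delta$-admissible. For $t$ in a small ball, Theorem \ref{kam} applies to $\tau^t$ and to $\tau'^t$.

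\smallskip
\emph{Step 2: the tori.} Put $\alpha(u)=\theta+\varepsilon u^{2s}$ and $\Omega=\{u:\alpha(u)\in\cD\}$. The set $\Omega$ depends only on $s$, and it contains the unit circle. The $4s$ points where $u^{2s}=\pm1$ cut the circle into open arcs, and these arcs lie in the interior of $\Omega$.

Regard $\beta$ as a function of $(\omega,\alpha)$. For $u\in\Omega$, Rouch\'e's theorem shows that the equation
$$u^{2s}=\hat u^{2s}+\varepsilon^{-1}\beta(\hat u^2,\alpha(u))$$
has a unique solution $\hat u$ with $|\hat u-u|<\delta$. This solution is continuous in $u$ and holomorphic in $t$. By implicit differentiation and Theorem \ref{kam}(2), it is holomorphic in $u\in\operatorname{int}\Omega$, with bounded derivative. For $\frac12<|\zeta|<2$ define
$$E_t(\zeta,u)=K\bigl((\zeta\hat u,\ \hat u/\zeta),\ \alpha(u)\bigr).$$
This map is within $3\delta$ of $E(\zeta,u)=(\zeta u,u/\zeta)$. By Theorem \ref{kam}(3),
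\begin{equation}\label{equiv}
\tau_j^t\circ E_t=E_t\circ\iota_j,\qquad\iota_1(\zeta,u)=(e^{i\alpha(u)}/\zeta,\,u),\quad\iota_2(\zeta,u)=(e^{-i\alpha(u)}/\zeta,\,u),
\end{equation}
wherever both sides are defined. On the torus $\T^2=\{|\zeta|=|u|=1\}$, the map $E_t$ is continuous, and it has bounded derivatives off finitely many circles. So it is Lipschitz there, uniformly in $t$. Define $E_t'$ in the same way from $\tau'^t$.

\smallskip
\emph{Step 3: a conjugacy matches the tori.} Let $\Phi$ be a conjugacy from $\tau^t$ to $\tau'^t$ with $|\Phi-\id|\le\delta$ on $\Delta_{10}$. We claim that
\begin{equation}\label{match}
\Phi\circ E_t=E_t'\quad\text{on }\T^2 .
\end{equation}
Let $u_0$ be the midpoint of one of the arcs. Choose a disc $B\subset\operatorname{int}\Omega$ about $u_0$ whose radius is small and depends only on $s$. Then $E$ is biholomorphic on $\{\frac12<|\zeta|<2\}\times B$. Let $B'$ be the concentric disc of half the radius. Since $\delta$ is small, the map
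$$C=(E_t')^{-1}\circ\Phi\circ E_t$$
is well defined and holomorphic on $\{\frac23<|\zeta|<\frac32\}\times B'$, and $C=\id+O(\delta)$. By \eqref{equiv}, it commutes with $\iota_1$ and $\iota_2$ for $\frac34<|\zeta|<\frac43$.

Write $C=(\zeta\,a(\zeta,u),\,g(\zeta,u))$ and $\mu(u)=e^{2i\alpha(u)}$. We have $\iota_1\iota_2(\zeta,u)=(\mu(u)\zeta,u)$. So, near $|\zeta|=1$,
$$g(\mu(u)\zeta,u)=g(\zeta,u),\qquad\mu(u)\,a(\mu(u)\zeta,u)=\mu(g)\,a(\zeta,u).$$
Expand in Laurent series in $\zeta$, and recall that $\mu(u)$ is not a root of unity. The first equation shows that $g$ does not depend on $\zeta$. The constant term of $a$ is close to $1$, so the second equation gives $\mu(g)=\mu(u)$. Hence $g^{2s}=u^{2s}$, and so $g=u$. The second equation now shows that $a$ does not depend on $\zeta$. Commutation with $\iota_1$ gives $a^2=1$, so $a=1$.

Thus $\Phi\circ E_t=E_t'$ for $|\zeta|=1$ and $u$ near $u_0$. Both sides are holomorphic in $u$ near the open arc, so they agree on it. By continuity we obtain \eqref{match}.

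\smallskip
\emph{Step 4: the integral.} For $x=(x_1,x_2)\in\Delta_{1/2}$ define
$$\Psi(t,x)=\frac1{2(2\pi i)^2}\int_{\T^2}E_t'\cdot E_t^*\left(\frac{d\xi\wedge d\eta}{(\xi-x_1)(\eta-x_2)}\right).$$
The integrand is bounded, and it is holomorphic in $(t,x)$ at almost every point of $\T^2$. So $\Psi$ is holomorphic.

Let $\Phi$ be as in Step 3. By \eqref{match}, the integral is that of the form
$$\frac{\Phi(\xi,\eta)\,d\xi\wedge d\eta}{(\xi-x_1)(\eta-x_2)}$$
over the Lipschitz cycle $E_t|_{\T^2}$. This form is closed on $\{\frac12<|\xi|,|\eta|<2\}$. In that domain the cycle is linearly homotopic to $E|_{\T^2}$, which covers the torus $\{|\xi|=|\eta|=1\}$ with degree $2$. By the formulas of Stokes and Cauchy, $\Psi(t,x)=\Phi(x)$.
\end{proof}

\subsection{End of the proof}

We work in the coordinates $(z,\tilde z)$. For $k\ge1$, let $\mathcal X_k$ be the set of couples $(t,\Phi)$ such that $t\in\mathcal E$, and $\Phi$ is holomorphic on $\Delta_{1/k}$ and is the conjugacy given by an equivalence from $M_t$ to $M_t'$. With locally uniform convergence in $\Phi$, the space $\mathcal X_k$ is second countable. The projections of the sets $\mathcal X_k$ cover $\mathcal E$.

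Let $(t_0,\Phi_0)\in\mathcal X_k$. After the linear change \eqref{lin} for the parameter $t_0$, Proposition \ref{formula} applies to $\tau^t$ and $\Phi_0^{-1}\tau'^t\Phi_0$. Put $\Psi_t=\Phi_0\circ\Psi(t,\cdot)$. Then $\Phi=\Psi_t$ for all $(t,\Phi)$ in a neighborhood of $(t_0,\Phi_0)$ in $\mathcal X_k$. In particular $\Psi_{t_0}=\Phi_0$.

Let $U\subset J$ be a small ball about $t_0$. Let $A$ be the set of $t\in U$ for which
$$\Psi_t(0)=0,\qquad\Psi_t\rho=\rho\Psi_t,\qquad\Psi_t\tau_j^t=\tau_j'^t\Psi_t\quad(j=1,2).$$
These are analytic equations in $t$, all defined on a common complex neighborhood of $U$. So $A$ is a closed real analytic subset of $U$. It contains the projection of a neighborhood of $(t_0,\Phi_0)$. Define $F$ by
$$F\circ\pi=\tfrac12\bigl(\pi'\Psi_t+\pi'\Psi_t\tau_1^t\bigr).$$
Then $F$ is holomorphic in $(z,w,t)$, and for $t\in A$ it is an equivalence from $M_t$ to $M_t'$. Countably many of these neighborhoods cover each $\mathcal X_k$. This proves Theorem \ref{thmA}.\qed

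\section{Proofs of Theorems \ref{thmB}, \ref{thmC} and \ref{thmD}}\label{sec:B}

Since $\gamma$ has non-zero derivative, the equation $2\cos\theta=1/\gamma$ expresses the parameter as a holomorphic function of $\theta$ near its central value $\theta_*\in[0,\frac\pi2)$. Real values of $\theta$ give real parameters. At a parabolic point, $\theta_*=0$ and this function is a double covering. We take for $\K$ the field of meromorphic functions near $\theta_*$, on a fixed disc. We let $D$ be a smaller closed disc about $\theta_*$, of radius at most $\frac1{20}$, which we may shrink finitely many times.

\subsection{Proof of Theorem \ref{thmB}}

Make the substitution \eqref{lin} and apply Lemma \ref{formal}(d) over $\K$ to both families. This gives $c,c'\in\K\setminus\{0\}$. Shrink $D$ so that $c$ and $c'$ have no zero or pole in $D\setminus\{\theta_*\}$.

Suppose that the families are formally equivalent at $t(\theta_0)$. Substituting $t=t(\theta)$, we get a conjugacy whose coefficients in the coordinates $(z,\tilde z)$ lie in $\C[[\theta-\theta_0]]$. By Lemma \ref{formal}(d) over $\C((\theta-\theta_0))$, we have $s=s'$, and this conjugacy is given by \eqref{conj}. Here $a$ is a power series with $a^{2s}=c/c'$ and $a(\theta_0)>0$, and these conditions determine $a$. In particular the formal equivalence is unique.

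Take first $\theta_0=\theta_*$. We see that $c/c'$ is holomorphic and positive at $\theta_*$. It is also real on the real axis. After shrinking $D$, it has a holomorphic root $a$ of order $2s$ that is positive on $D\cap\R$. Let $\Phi$ be the conjugacy \eqref{conj} over $\K$ with this $a$, written in the coordinates $(z,\tilde z)$.

By Lemma \ref{formal}, the coefficients of $\Phi$ can have poles in $D$ only at $\theta_*$ and at points of $\pi\Q$. At each of these points, $\Phi$ coincides with the conjugacy supplied by the hypothesis. So its coefficients are holomorphic near $D$.

On $\partial D$, the substitution \eqref{lin}, its inverse, and the functions $a$, $1/c$ and $1/c'$ are bounded. Corollary \ref{radius}(b) shows that, for non-real $\theta\in\partial D$, the series $\Phi$ converges and is bounded by $1$ for $|x|<\kappa|\IM\theta|^{102(s+1)}$, with $\kappa>0$ independent of $\theta$. By Lemma \ref{max}, $\Phi$ converges near $(\theta_*,0)$.

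In a suitable local coordinate, $t(\theta)-t_*$ is the first or the second power of that coordinate. So the formal conjugacy at $t_*$ converges as a series in $(z,\tilde z,t-t_*)$. Hence the formal equivalence converges too.\qed

\subsection{Proof of Theorem \ref{thmC}}

Assume (ii), and let $\Phi$ be the corresponding conjugacy. Its coefficients are holomorphic on a common neighborhood of $\theta_*$, and its linear part is positive. By Lemma \ref{formal}(d), $(s,\varsigma)=(s',\varsigma')$ and $N'=\Phi\circ N$. Hence $N'=(\Phi\circ H)\circ P_{\theta_0}$ at each exceptional $\theta_0$ in that neighborhood. Lemma \ref{factor} gives $P_{\theta_0}'=P_{\theta_0}$, which is (i).

Assume (i). Then $N'\circ N^{-1}$ is a real conjugacy with positive linear part. At each exceptional $\theta_0$ near $\theta_*$ it equals $H'\circ H^{-1}$. So its coefficients have no poles in a neighborhood of $\theta_*$, and it defines a formal equivalence at every real parameter there. Theorem \ref{thmB} gives (ii).

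Clearly (ii) implies (iii). If $t_*$ is regular and non-exceptional, then $M_{t_*}$ is non-degenerate, so (iii) says that $t_*\in\mathcal E$. The exceptional parameters are countable. By Corollary \ref{corA}, (iii) implies (ii) for all but countably many $t_*$.\qed

\subsection{Proof of Theorem \ref{thmD}}

A holomorphic flattening or normalization at $p$ gives one at every nearby singular point. So the conditions are necessary, and we prove that they are sufficient. The formal property in question holds at $p$ itself, by hypothesis if $p$ is exceptional and automatically otherwise.

Complexify $\Gamma$ to a holomorphic curve $q(\theta)\in\cM$ of common fixed points of $\tau_1$ and $\tau_2$, with $q(\theta_*)=p$. Fix holomorphic coordinates on $\cM$. Expanding $\tau$ at $q(\theta)$ gives a formal pair over $\K$.

The linear parts of this pair are reflections whose product has the eigenvalues $e^{\pm2i\theta}$. Take an eigenvector $f_1$ for $e^{2i\theta}$, the vector $f_2=e^{i\theta}d\tau_1(f_1)$, and a basis of the common fixed space. This is a frame over $\K$ in which the linear part of the pair is $T^\theta$. After shrinking $D$, the frame is holomorphic and invertible on $D\setminus\{\theta_*\}$. Let $Z_\theta$ be the field of Lemma \ref{formal}(c), written in the fixed coordinates centered at $q(\theta)$. Its coefficients lie in $\K$, and their poles in $D$ belong to $\{\theta_*\}\cup\pi\Q$.

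Any formal series at $q(\theta_0)$ can be \emph{re-expanded} at $q(\theta)$, by substituting the Taylor series of $q$ at $\theta_0$. The result has coefficients in $\C[[\theta-\theta_0]]$. This operation respects products, derivatives and compositions.

\medskip
\noindent\emph{Proof of} (b). Let $\theta_0\in D$ be a possible pole. Let $\hat N$ be a real formal conjugacy from $T^{\hat\Theta}$ to the pair at $q(\theta_0)$. The formal curve $\hat N^{-1}(q(\theta))$ is fixed by $T_1^{\hat\Theta}T_2^{\hat\Theta}$. Since $e^{2i\theta_0}\ne1$, it has the form $(0,0,y(\theta))$. Comparing eigenvalues, and using $\hat\Theta(0)=\theta_0\in(0,\frac\pi2)$, we get $\hat\Theta(0,y(\theta))=\theta$.

So the re-expansion of $\hat N$ along this curve is a conjugacy from a normal form over $\C((\theta-\theta_0))$. By Lemma \ref{formal}(c), $Z_\theta$ is the re-expansion of $\hat N_*Z_0$. Hence it has no pole at $\theta_0$.

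By Corollary \ref{radius}(a) and Lemma \ref{max}, the field $Z=Z_{\theta_*}$ converges. It equals $\hat N_*Z_0$, where $\hat N$ is a real formal normalization at $p$. So its flow $\Phi_\varphi$ is $2\pi$-periodic, and it is reversed by $\tau_1$, $\tau_2$ and $\rho$. Choose holomorphic coordinates in which $\rho(x)=\bar x$ and $\hat N$ is tangent to the identity. The average
$$\frac1{2\pi}\int_0^{2\pi}R_{-\varphi}\circ\Phi_\varphi\,d\varphi$$
is a real holomorphic change of coordinates that carries $\Phi_\varphi$ to $R_\varphi$. In the new coordinates the involutions have the form \eqref{prenf}, with convergent coefficients and $A_2=\bar A_1$. The remaining step in the proof of Lemma \ref{formal}(a) is convergent and real. It gives the normal form.

\medskip
\noindent\emph{Proof of} (a). Choose coordinates $(z,w_1,\dots,w_{n-1})$ on $\C^n$ such that $dz\ne0$ on the complex tangent line at $p$. We regard them as $\tau_1$-invariant functions on $\cM$. Let $\ell$ be a defining function of the fixed hypersurface of $\tau_1$. The series $Z_\theta z$ and $Z_\theta w_i$ change sign under $\tau_1$, so they are divisible by $\ell$.

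The plane spanned by $f_1$ and $f_2$ contains the $(-1)$-eigenline of $d\tau_2$. At $p$, the map $d\pi$ sends this line onto the complex tangent line. So, for $\theta\in D\setminus\{\theta_*\}$, the linear part of $z$ in our frame is $b(\xi+e^{i\theta}\eta)$ plus a linear form in $y$, with $b\ne0$. Hence $Z_\theta z$ has the non-zero linear part $ib(\xi-e^{i\theta}\eta)$, and $Z_\theta z/\ell$ is a unit. We may therefore define the formal series
$$Y_i=Z_\theta w_i/Z_\theta z .$$
Their coefficients lie in $\K$, and their poles in $D$ belong to $\{\theta_*\}\cup\pi\Q$.

Let $\theta_0$ be one of these points. Let $F=(F_1,\dots,F_{n-1})$ be formal flattening functions at $q(\theta_0)$. Since they are real on $M$, the series $F_i\circ\pi$ are invariant under $\tau_1$ and $\tau_2$, and the $dF_i$ vanish on the complex tangent line. In particular $\partial F/\partial w$ is invertible. By Lemma \ref{formal}(c), $Z_\theta$ annihilates the re-expansions of the $F_i\circ\pi$. By the chain rule, $(Y_1,\dots,Y_{n-1})$ is the re-expansion of
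\begin{equation}\label{slope}
-\bigl((\partial F/\partial w)^{-1}\,\partial F/\partial z\bigr)\circ\pi .
\end{equation}
So it has no pole at $\theta_0$.

Let $\theta\in\partial D$ be non-real, and let $r$ be as in Corollary \ref{radius}. By part (a) of that corollary and the Schwarz lemma, $Z_\theta z/\ell$ and $Z_\theta w_i/\ell$ are uniformly bounded on a ball about $q(\theta)$ of radius comparable to $r$. At the center, $|Z_\theta z/\ell|$ is bounded below uniformly on $\partial D$. So the $Y_i$ are uniformly bounded on a smaller ball, still of radius comparable to $r$. By Lemma \ref{max}, the series \eqref{slope} converges for $\theta_0=\theta_*$.

This series is $\tau_1$-invariant. Hence $Y=\partial_z+\sum Y_i\,\partial_{w_i}$ is a non-singular holomorphic vector field at $p\in\C^n$. In the formal coordinates $(z,F)$ it equals $\partial_z$. Let $G_1,\dots,G_{n-1}$ be holomorphic first integrals of $Y$ with independent differentials. They are formal functions of $F$, so each $G_i\circ\pi$ is invariant under $\tau_1$ and $\tau_2$. The same is then true of $\overline{G_i\circ\pi\circ\rho}$, which therefore equals $G_i^*\circ\pi$ for a holomorphic function $G_i^*$.

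The functions $G_i+G_i^*$ and $\sqrt{-1}\,(G_i-G_i^*)$ are real on $M$. The span of their differentials contains every $dG_i$. So $n-1$ of them have independent differentials, and $M$ is holomorphically flat at $p$.\qed

\section{The cohomological equation: proof of Lemma \ref{split}}\label{sec:coh}

Let $R_\varphi$ and $S$ act trivially on $\alpha$. For real $\varphi$ they preserve $W$ and the norm. A vector field $v$ has \emph{weight} $k$ if $R_\varphi^*v=e^{ik\varphi}v$. We have $f=\sum_{k\in\Z}f_k$, where
$$f_k=\frac1{2\pi}\int_0^{2\pi}e^{-ik\varphi}R_\varphi^*f\,d\varphi$$
has weight $k$ and $|f_k|\le\delta^{100}$. Put $g_k=S^*f_{-k}$, which also has weight $k$.

The field $f_k$ vanishes to order at least $|k|-1$ on $\{\xi=\eta=0\}$. By the Schwarz lemma, on $W(r-\delta,\delta^8)$,
$$\sum_{|k|>\delta^{-2}}|f_k|\le\sum_{|k|>\delta^{-2}}(1-\delta/5)^{|k|-1}\le\delta^{200}.$$
So it suffices to solve $v_2-v_1=\sum_{|k|\le\delta^{-2}}f_k$.

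Let $\nil v=v^\alpha Z_0$, where $v^\alpha$ is the $\alpha$-component of $v$. The operator $\nil$ preserves weights and has norm at most $5$. It satisfies $\nil^2=0$ and $S^*\nil=-\nil S^*$. On fields of weight $k$, the pull-back by $(x,\alpha)\mapsto(R_\alpha x,\alpha)$ is given by
$$L=e^{ik\alpha}(1-\nil).$$
This formula makes sense on all of $W$, and $S^*L=L^{-1}S^*$. A field $v$ is $\cT_1$-invariant if $S^*v=Lv$, and $\cT_2$-invariant if $S^*v=L^{-1}v$.

\medskip
\noindent\emph{Non-zero weights.} For $0<|k|\le\delta^{-2}$ put
$$v_{1,k}=(L^{-1}-L)^{-1}(g_k-L^{-1}f_k),\qquad v_{2,k}=(L^{-1}-L)^{-1}(g_k-Lf_k).$$
Then $v_{2,k}-v_{1,k}=f_k$. Moreover,
$$S^*v_{1,-k}=(L-L^{-1})^{-1}(f_k-Lg_k)=Lv_{1,k},$$
and in the same way $S^*v_{2,-k}=L^{-1}v_{2,k}$.

For $m=0,\pm1$ we have
$$(L^{-1}-L)^{-1}L^m=h_m(k\alpha)+ih_m'(k\alpha)\,\nil,\qquad h_m(u)=\frac{i\,e^{imu}}{2\sin u}.$$
On the whole complex plane, $|h_m(u)|+|h_m'(u)|\le C\bigl(1+\dist(u,\pi\Z)^{-2}\bigr)$. In particular there is no growth with $|\IM u|$, and this is why complex frequencies are allowed. On $W$ we have $\dist(k\alpha,\pi\Z)\ge\delta^5-\delta^6\ge\delta^5/2$. Hence $|v_{j,k}|\le C\delta^{90}$.

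\medskip
\noindent\emph{Weight zero.} Let $f^+=\frac12(f_0+g_0)$, so that $S^*f^+=f^+$. The field $f_0-f^+$ has weight zero and changes sign under $S$. So it equals $bZ_0$ for a function $b$ of $(I,\alpha)$, and $|b|\le\delta^{100}$ by the Schwarz lemma. Put
$$v_{1,0}=\bigl(1+\tfrac12\nil\bigr)\bigl(-\tfrac12f^+-b\,\partial_\alpha\bigr),\qquad v_{2,0}=\bigl(1-\tfrac12\nil\bigr)\bigl(\tfrac12f^+-b\,\partial_\alpha\bigr).$$
Then $v_{2,0}-v_{1,0}=f^++bZ_0=f_0$. In weight zero $L=1-\nil$, so $S^*v_{1,0}=Lv_{1,0}$ and $S^*v_{2,0}=L^{-1}v_{2,0}$.

\medskip
The fields $v_j=\sum_{|k|\le\delta^{-2}}v_{j,k}$ have the required invariance, and $|v_j|\le C\delta^{88}\le\delta^{87}$. This proves the lemma.\qed

\begin{thebibliography}{99}

\bibitem{AG} P. Ahern and X. Gong, \emph{Real analytic manifolds in $\C^n$ with parabolic complex tangents along a submanifold of codimension one}, Ann. Fac. Sci. Toulouse Math. 18 (2009), 1--64.

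\bibitem{Ar} V. I. Arnold, \emph{Small denominators I. Mappings of the circle onto itself}, Izv. Akad. Nauk SSSR Ser. Mat. 25 (1961), 21--86.

\bibitem{Bi} E. Bishop, \emph{Differentiable manifolds in complex Euclidean space}, Duke Math. J. 32 (1965), 1--21.

\bibitem{CMS} C. Carminati, S. Marmi and D. Sauzin, \emph{There is only one KAM curve}, Nonlinearity 27 (2014), 2035--2062.

\bibitem{Ch} D. Chen, \emph{Sharpness of the Brjuno condition for hyperbolic Bishop surfaces}, arXiv:2611.30985.

\bibitem{CK} A. Connes and D. Kreimer, \emph{Renormalization in quantum field theory and the Riemann--Hilbert problem II}, Comm. Math. Phys. 216 (2001), 215--241.

\bibitem{FS} C. Fierobe and A. Sorrentino, \emph{On the existence of periodic invariant curves for analytic families of twist maps and billiards}, arXiv:2407.17090.

\bibitem{Go94} X. Gong, \emph{On the convergence of normalizations of real analytic surfaces near hyperbolic complex tangents}, Comment. Math. Helv. 69 (1994), 549--574.

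\bibitem{Go96} X. Gong, \emph{Fixed points of elliptic reversible transformations with integrals}, Ergodic Theory Dynam. Systems 16 (1996), 683--702.

\bibitem{Go04} X. Gong, \emph{Existence of real analytic surfaces with hyperbolic complex tangent that are formally but not holomorphically equivalent to quadrics}, Indiana Univ. Math. J. 53 (2004), 83--95.

\bibitem{GS} X. Gong and L. Stolovitch, \emph{A survey on normal forms of real submanifolds with CR singularity}, arXiv:2605.13157.

\bibitem{Hu} X. Huang, \emph{On an $n$-manifold in $\C^n$ near an elliptic complex tangent}, J. Amer. Math. Soc. 11 (1998), 669--692.

\bibitem{HY} X. Huang and W. Yin, \emph{A Bishop surface with a vanishing Bishop invariant}, Invent. Math. 176 (2009), 461--520.

\bibitem{Il} Yu. S. Ilyashenko, \emph{Divergence of series reducing an analytic differential equation to linear normal form at a singular point}, Funct. Anal. Appl. 13 (1979), 227--229.

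\bibitem{KS} M. Klime\v{s} and L. Stolovitch, \emph{Reversible parabolic diffeomorphisms of $(\C^2,0)$ and exceptional hyperbolic CR-singularities}, arXiv:2204.09449.

\bibitem{Kr} R. Krikorian, \emph{On the divergence of Birkhoff normal forms}, Publ. Math. IH\'ES 135 (2022), 1--181.

\bibitem{Mo67} J. Moser, \emph{Convergent series expansions for quasi-periodic motions}, Math. Ann. 169 (1967), 136--176.

\bibitem{Mo85} J. Moser, \emph{Analytic surfaces in $\C^2$ and their local hull of holomorphy}, Ann. Acad. Sci. Fenn. Ser. A I Math. 10 (1985), 397--410.

\bibitem{MW} J. Moser and S. Webster, \emph{Normal forms for real surfaces in $\C^2$ near complex tangents and hyperbolic surface transformations}, Acta Math. 150 (1983), 255--296.

\bibitem{PM} R. P\'erez-Marco, \emph{Convergence or generic divergence of the Birkhoff normal form}, Ann. of Math. 157 (2003), 557--574.

\bibitem{Ri} E. Risler, \emph{Lin\'earisation des perturbations holomorphes des rotations et applications}, M\'em. Soc. Math. Fr. 77 (1999).

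\bibitem{SZ} L. Stolovitch and Z. Zhao, \emph{Geometry of hyperbolic Cauchy--Riemann singularities and KAM-like theory for holomorphic involutions}, Math. Ann. 386 (2023); arXiv:2203.14584.

\bibitem{Zu} N. T. Zung, \emph{Convergence versus integrability in Birkhoff normal form}, Ann. of Math. 161 (2005), 141--156.

\end{thebibliography}

\end{document}
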